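\documentclass[letterpaper,11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,enumitem,hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}{Claim}
\newcommand{\cG}{\mathcal G}
\newcommand{\cT}{\mathcal T}
\newcommand{\cF}{\mathcal F}
\newcommand{\cL}{\mathcal L}
\DeclareMathOperator{\rk}{rk}

\title{The induced grid theorem: Dominated separators and the induced Erd\H{o}s--P\'osa property for planar induced minors}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that for every planar graph $H$, every graph with no $H$ induced minor has a tree-decomposition in which each bag is covered by a bounded number of closed neighborhoods. This settles the conjecture of Gartland and Lokshtanov on dominated balanced separators. We also settle the conjecture of Czy\.zewska, Masa\v{r}\'ik, Pilipczuk, Reinald and Rz\k{a}\.zewski that planar induced minors have the induced Erd\H{o}s--P\'osa property, which extends a theorem of Chudnovsky, Reinald and Thomass\'e from minors to induced minors.

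The main tool is a thinning operation. It deletes almost all the neighbors of arbitrarily many vertices, while decreasing by only a constant factor the number of neighborhoods needed to separate two given sets.
\end{abstract}

\section{Introduction}

By the grid theorem of Robertson and Seymour~\cite{RS}, graphs excluding a planar minor have bounded tree-width. Small balanced separators and the Erd\H{o}s--P\'osa property of planar minors both follow from it. When a planar graph is only excluded as an \emph{induced} minor, large cliques are allowed, and the natural remedy is to count closed neighborhoods instead of vertices. Both consequences have been conjectured to survive this change. Gartland and Lokshtanov~\cite{Gartland} conjectured that graphs excluding a planar induced minor have balanced separators made of boundedly many neighborhoods. Czy\.zewska, Masa\v{r}\'ik, Pilipczuk, Reinald and Rz\k{a}\.zewski~\cite{CMPRR}, strengthening a conjecture of Ahn, Gollin, Huynh and Kwon~\cite{AGHK}, conjectured that for planar $H$, either there are $k$ pairwise anticomplete induced minor models of $H$, or $f(k)$ neighborhoods meet all such models.

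These conjectures were known for particular graphs $H$, including long cycles and long thetas~\cite{CMPRR} and, for separators, heeled caterpillars~\cite{CMPR}. For arbitrary planar $H$, Korhonen~\cite{Korhonen} bounded the tree-width by a function of the maximum degree, and Hickingbotham, Illingworth, Micek and Walczak~\cite{HIMW} made this function polynomial. Chudnovsky, Reinald and Thomass\'e~\cite{CRT} proved the packing statement for ordinary minor models by reducing protrusions. They point to the two conjectures above, and to the prospect of an induced grid theorem. They also remark that their proof exhibits no width parameter that would explain their result.

Our main result is this induced grid theorem.

\begin{theorem}\label{thm:grid}
For every planar graph $H$ there is an integer $c$ such that every graph with no $H$ induced minor has a tree-decomposition in which every bag is contained in $N[Z]$ for some set $Z$ of at most $c$ vertices.
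\end{theorem}

Grids show that planarity is necessary. Theorem~\ref{thm:grid} bounds the tree-width of these graphs by $c(\Delta+1)$, where $\Delta$ is the maximum degree. It also contains the conjecture of Gartland and Lokshtanov.

\begin{theorem}\label{thm:sep}
For every planar graph $H$ there is an integer $c$ such that every graph $G$ with no $H$ induced minor, with any nonnegative vertex weights, has a set $Z$ of at most $c$ vertices for which every component of $G-N[Z]$ has at most half of the total weight.
\end{theorem}

Next comes the induced Erd\H{o}s--P\'osa property for planar induced minors.

\begin{theorem}\label{thm:EP}
For every planar graph $H$ there is a function $f$ such that, for every $k$, every graph $G$ has either $k$ pairwise anticomplete induced minor models of $H$, or a set $Z$ of at most $f(k)$ vertices such that $G-N[Z]$ has no $H$ induced minor.
\end{theorem}

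In fact, once a planar induced minor is excluded, \emph{every} family of connected sets has the induced Erd\H{o}s--P\'osa property (Theorem~\ref{thm:families}). This recovers the Erd\H{o}s--P\'osa theorem of~\cite{CRT}, and proves the induced Menger conjecture for these graphs. All of our results derive from the following statement. A \emph{bramble} is a family of connected vertex sets, any two of which intersect or are joined by an edge~\cite{ST}.

\begin{theorem}\label{thm:bramble}
For every planar graph $H$ there is an integer $c$ such that, for every bramble of a graph with no $H$ induced minor, there is a set $Z$ of at most $c$ vertices such that $N[Z]$ meets all its members.
\end{theorem}

\paragraph{Structure of the paper}
After an overview, Section~\ref{sec:prelim} gives the definitions and the two external results that we use. Section~\ref{sec:coarse} proves Theorem~\ref{thm:bramble} with balls of bounded radius in place of neighborhoods. Section~\ref{sec:tracks} studies sets that cross many columns, and Section~\ref{sec:thin} introduces thinning. Section~\ref{sec:link} uses thinning to find anticomplete paths. We prove Theorem~\ref{thm:bramble} in Section~\ref{sec:spider} and deduce Theorems~\ref{thm:grid}--\ref{thm:EP} in Section~\ref{sec:cons}.

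\subsection{Overview of the proof}

Given a bramble that no few neighborhoods hit, we look for a subdivided clique as an induced minor. Its edges and its branch sets come from separate arguments.

The edges come from a linkage theorem (Theorem~\ref{thm:link}): if none of $p$ pairs of sets is separated by few neighborhoods, then the pairs can be joined by anticomplete paths. Under the stronger assumption that no few \emph{balls} separate a pair, this follows from Section~\ref{sec:coarse}. So we delete vertices until all the separators made of few balls have disappeared. A minimum cost flow tells us where to delete, and its dual arranges these places along a line.

There may be arbitrarily many such places, and the losses could add up. Here we use the excluded induced minor. If many anticomplete sets cross a long stretch of the line, then few vertices dominate them. The stretch therefore contains a few connected sets that survive the deletions and meet every path crossing it. We reroute paths through these sets, so that a separator only benefits from the deletions made close to it on the line.

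The linkage theorem gives no control on where the paths go. We thus need branch sets that a path cannot touch by accident. We use \emph{spiders}, whose legs each have a single neighbor in the rest of the graph. Lemma~\ref{lem:spider} finds a spider that is well connected to the bramble.

\paragraph{Concluding remarks.}
Our constants are very large and we do not estimate them. The induced Menger conjecture for arbitrary graphs is not settled here, since thinning relies on the excluded planar graph. Unlike the grid theorem, Theorem~\ref{thm:grid} does not make Maximum Independent Set tractable: the problem is NP-hard when the $5\times5$ grid is excluded as an induced minor~\cite{BC}.

\section{Preliminaries}\label{sec:prelim}

Graphs are finite and simple. Two vertex sets \emph{touch} if they intersect or are joined by an edge, and are \emph{anticomplete} otherwise. A set $Z$ \emph{dominates} a family of sets if it touches each of them. The \emph{radius} of a connected set is measured in the subgraph it induces, whereas the \emph{diameter} of a set is measured in the ambient graph. A set $X$ \emph{separates} a pair $(A,B)$ in a graph $K$ if it meets every path of $K$ from $A\cap V(K)$ to $B\cap V(K)$. The pair is \emph{$x$-robust} in $K$ if no set $N_K[Z]$ with $Z\subseteq V(K)$ and $|Z|\le x$ separates it.

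We fix a planar graph $H$ on $h\ge2$ vertices, and let $\cG$ be the class of graphs with no $H$ induced minor. All constants may depend on $H$. The 1-subdivision of $K_h$ contains $H$ as an induced minor, and so does every subdivision of a large enough wall. We use the grid theorem in the following form.

\begin{theorem}[\cite{RS}]\label{thm:RS}
There is an integer $w$ such that every graph of tree-width at least $w$ has a subgraph which is a subdivided wall of minimum degree two and is not in $\cG$.
\end{theorem}

The second external result is that $\cG$ has bounded asymptotic dimension.

\begin{theorem}[\cite{HIMW}]\label{thm:dim}
There is an integer $d$ such that for every $r$ there is an $r'$ with the following property. The vertex set of every $G\in\cG$ is covered by $d+1$ families $\mathcal U_0,\dots,\mathcal U_d$ of sets of diameter at most $r'$, where distinct sets of the same family are at distance more than $r$.
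\end{theorem}

The constants $w$ and $d$ are fixed from now on. The next lemma is the usual shifting argument.

\begin{lemma}\label{lem:shift}
For all $s,r\ge1$ there is $R(s,r)$ such that every $G\in\cG$ has $s$ partitions of $V(G)$ into classes of diameter at most $R(s,r)$ with the following property. Every set of diameter at most $r$ lies within a single class in all but at most $d+1$ of the partitions.
\end{lemma}

\begin{proof}
Apply Theorem~\ref{thm:dim} with $(2s+1)r$. For $\sigma\in[s]$ and a vertex $v$, take the least $i$ such that some $U\in\mathcal U_i$ is within distance $\sigma r$ of $v$. This $U$ is unique, and we put $v$ in the class $(i,U)$ of partition $\sigma$.

Let $B$ have diameter at most $r$. For each $i$, there is at most one $\sigma$ such that some but not all vertices of $B$ are within distance $\sigma r$ of $\bigcup\mathcal U_i$. For each remaining $\sigma$, all the vertices of $B$ receive the same $i$, and hence the same $U$.
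\end{proof}

Given a bramble of $G$ and $X\subseteq V(G)$, let $\beta(X)$ be the vertex set of the component of $G-X$ that contains the members avoiding $X$. If there is no such member, let $\beta(X)=\emptyset$. Note that $X\subseteq X'$ implies $\beta(X')\subseteq\beta(X)$. Brambles control packings through a standard divide and conquer argument.

\begin{lemma}\label{lem:pack}
For all $c,k$ there is $f(c,k)$ with the following property. Suppose that every bramble of $G$ is hit by $c$ balls of radius $r$, and let $\cF_1,\dots,\cF_k$ be families of connected sets. Then either there are pairwise anticomplete sets $F_1\in\cF_1,\dots,F_k\in\cF_k$, or some $\cF_i$ is hit by $f(c,k)$ balls of radius $r$.
\end{lemma}

\begin{proof}
Let $f(c,1)=0$ and $f(c,k)=3f(c,k-1)+2c$. Consider a counterexample with $k$ minimum, so $k\ge2$. Call $U$ \emph{$i$-rich} if the members of $\cF_i$ contained in $U$ cannot be hit by $f(c,k-1)$ balls.

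Let $X$ be a union of at most $2c$ balls, and split the components of $G-X$ into two sides. For each $i$, some side is $i$-rich. If both sides were $1$-rich, we could assign each index to a side rich for it, using both sides, and conclude by minimality of $k$. So exactly one side is $1$-rich. A minimal $1$-rich union of components is then a single component. Indeed, otherwise $G-X$ splits into three unions of components, none of them $1$-rich, and $f(c,k)$ balls hit $\cF_1$. Thus $G-X$ has a unique $1$-rich component $C(X)$.

If $X$ and $X'$ are unions of at most $c$ balls, then $C(X\cup X')\subseteq C(X)\cap C(X')$. So these components form a bramble that no $c$ balls hit, a contradiction.
\end{proof}

\section{Hitting brambles with balls}\label{sec:coarse}

An \emph{$r$-blob} of $G$ is a connected set of diameter at most $r$ in $G$. We sparsify the families of Theorem~\ref{thm:dim} one at a time, in the spirit of the bounded degree arguments of~\cite{Korhonen,GKL,HNST}. The point is to control the number of vertices of degree at least three in a blob, independently of its diameter.

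\begin{lemma}\label{lem:clean}
For all $p,x$ there is an $r$ with the following property. Consider at most $p$ pairs of vertex sets of $G\in\cG$, none of which is separated by $x$ many $r$-blobs. Then $G$ has an induced subgraph $K$ with a partition into connected parts such that the quotient has tree-width less than $w$, and no pair is separated in $K$ by $x$ parts.
\end{lemma}

\begin{proof}
Let $s=x(d+1)+1$ and $b=6ps(x+1)$. Apply Theorem~\ref{thm:dim} with $6b+3$, and let $U_i$ be the set of vertices within distance $3b+1$ of $\bigcup\mathcal U_i$. The components of $G[U_i]$ have diameter at most some constant $a$, and the closed neighborhood of every $3b$-blob lies in some $U_i$. Define
\[
r_{d+1}=3b,\qquad r_i=R(s,r_{i+1}+2a)+2a\quad(0\le i\le d),\qquad r=r_0 .
\]
We construct induced subgraphs $G=K_0\supseteq\dots\supseteq K_{d+1}$ such that no pair is separated in $K_i$ by $x$ many $r_i$-blobs contained in $K_i$. Diameters are always measured in $G$.

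Given $K_i$, call \emph{atoms} the components of its subgraph induced by $U_i\cap V(K_i)$. Take the $s$ partitions of Lemma~\ref{lem:shift} for the diameter $r_{i+1}+2a$. In each of them, move every atom into the class of one of its vertices, and then split the classes into their components in $K_i$. We obtain $s$ partitions of $V(K_i)$ into $r_i$-blobs, none of which splits an atom.

For each partition and each pair, Menger's theorem in the quotient gives $x+1$ paths joining the pair, no two of which meet the same part. We choose them so that each path meets each atom in a subpath or not at all, and we mark the ends of these subpaths. An atom receives at most $b/3$ marks in total. Its \emph{core} is a minimal connected subset containing its marked vertices, and is empty if there are none. Let $K_{i+1}$ be induced by the cores and by the vertices of the paths outside the atoms.

Consider $x$ many $r_{i+1}$-blobs in $K_{i+1}$. Each of them, together with the atoms it meets, has diameter at most $r_{i+1}+2a$. So in one of the $s$ partitions, each blob lies in a single part. For each pair, one of the corresponding paths avoids these $x$ parts, and it can be rerouted through the cores. Hence $K_{i+1}$ is as required.

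A core induces a graph with at most $b$ vertices of degree at least three. To see this, consider the incidence tree of its vertices and blocks. By minimality, every vertex that is not a cutvertex is marked, so the tree has at most $b/3$ leaves. The degrees of its nodes of degree at least three thus sum to at most $b$. A vertex of degree at least three in the core is such a node, or is adjacent to one.

Let $K=K_{d+1}$, and call its vertices of degree at least three \emph{branch vertices}. A $3b$-blob in $K$ lies, together with its neighbors in $K$, in one core. So it contains at most $b$ branch vertices. Call \emph{clusters} the components of the subgraph of $K$ induced by the branch vertices and their neighbors. A cluster with more than $b$ branch vertices would contain a connected set of at most $3b+1$ vertices including $b+1$ branch vertices. Hence every cluster has at most $b$ branch vertices, and is a $3b$-blob.

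Partition $K$ into the clusters and singletons. No $x$ parts separate a pair. In the quotient, no two vertices of degree at least three are adjacent, so every subgraph of minimum degree two is induced. The quotient belongs to $\cG$, so its tree-width is less than $w$ by Theorem~\ref{thm:RS}.
\end{proof}

\begin{theorem}\label{thm:coarse}
There are positive integers $c_0$ and $\rho$ such that every bramble of a graph in $\cG$ is hit by $c_0$ balls of radius $\rho$.
\end{theorem}

\begin{proof}
Let $c_0=10w$ and $s=10w(d+1)$. Let $r$ be given by Lemma~\ref{lem:clean} for $p=2^{sc_0}$ and $x=w$, and let $\rho=R(s,r)$. Suppose that some bramble of $G\in\cG$ is not hit by $c_0$ balls of radius $\rho$. Take the partitions of Lemma~\ref{lem:shift} and split their classes into components, to obtain partitions $\mathcal P_1,\dots,\mathcal P_s$ into $\rho$-blobs.

For each $\sigma$, choose $\mathcal X_\sigma\subseteq\mathcal P_\sigma$ of size at most $c_0$ minimizing $|\beta(\bigcup\mathcal X_\sigma)|$. This minimum is positive, so $|\mathcal X_\sigma|=c_0$. We claim that if $\mathcal Y$ consists of at most $w$ parts of $\mathcal P_\sigma$, then $\beta(\bigcup\mathcal Y)$ contains at least $c_0-w$ parts of $\mathcal X_\sigma$. Let $\mathcal X'$ consist of $\mathcal Y$ and of the parts of $\mathcal X_\sigma$ contained in $\beta(\bigcup\mathcal Y)$. Then $\beta(\bigcup\mathcal X')$ avoids $\bigcup\mathcal X_\sigma$, so it is contained in $\beta(\bigcup\mathcal X_\sigma)$. If $|\mathcal X'|<c_0$, adding a part inside $\beta(\bigcup\mathcal X')$ contradicts the choice of $\mathcal X_\sigma$. This proves the claim.

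Let $W$ be a multiset of $sc_0$ vertices, one from each part of each $\mathcal X_\sigma$. A union $X$ of $w$ many $r$-blobs is contained in $w$ parts of $\mathcal P_\sigma$ for at least $0.9s$ values of $\sigma$. So $\beta(X)$ contains at least $0.81|W|$ elements of $W$. Hence $X$ separates no bipartition $(W_1,W_2)$ of $W$ with $|W_1|,|W_2|\ge|W|/4$.

Apply Lemma~\ref{lem:clean} to these bipartitions. The quotient of $K$ has tree-width less than $w$, so there are at most $w$ parts whose deletion leaves at most $|W|/2$ elements of $W$ in each component. Regard the elements of $W$ outside these components as singletons. Grouping the components and singletons gives one of our bipartitions, separated in $K$ by $w$ parts. This is a contradiction.
\end{proof}

We fix $c_0$ and $\rho$ for the rest of the paper.

\section{Tracks and columns}\label{sec:tracks}

We now show that if a family of \emph{tracks} crosses many \emph{columns}, then the family is small. Let $m=2^h\binom h2$.

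\begin{lemma}\label{lem:star}
For all $r,b$ there is $g(r,b)\ge1$ with the following property. Let $\cT$ be an indexed family of connected sets of $G\in\cG$, and let $\mu$ be a monotone subadditive function on its subfamilies with $\mu(\emptyset)=0$. Suppose that:
\begin{itemize}[nosep]
\item the members touching any given vertex form a subfamily with $\mu\le1$;
\item the members touching any given member form a subfamily with $\mu\le b$;
\item there are pairwise anticomplete connected sets $C_1,\dots,C_m$ of radius at most $r$, each of which touches every member.
\end{itemize}
Then $\mu(\cT)\le g(r,b)$.
\end{lemma}

\begin{proof}
Suppose that $\mu(\cT)$ is large. Let $o_l$ be a center of $C_l$, and let $\cL_l$ be the set of paths of $C_l$ that start at $o_l$ and have length at most $r$. Discard the members touching some $o_l$, and let $I=[m]$.

We choose members $T_1,\dots,T_h$ in turn, shrinking $\cT$, $I$ and the sets $\cL_l$ as we go. For $l\in I$, we maintain that $\cL_l$ is closed under taking prefixes, that its paths touch no chosen member, and that every member of $\cT$ touches one of its paths.

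For $T\in\cT$, let $\phi_l(T)$ be the number of paths of $\cL_l$ that do not touch $T$. Suppose that $\mathcal A,\mathcal B\subseteq\cT$ both have $\mu\ge x>0$. Take the least $\theta$ such that, in one of the two families, the members with $\phi_l\le\theta$ have $\mu\ge x/2$. In the other family, the members with $\phi_l\ge\theta$ then have $\mu\ge x/2$ by subadditivity. Starting from $\mathcal A=\mathcal B=\cT$, restrict the two families in this way for each $l\in I$. After possibly exchanging them and discarding at most half of $I$, we have $\mu(\mathcal A),\mu(\mathcal B)\ge2^{-m}\mu(\cT)$ and
\[
\phi_l(T)\le\phi_l(T')\qquad\text{for all }l\in I,\ T\in\mathcal A,\ T'\in\mathcal B.
\]

Choose $T_i\in\mathcal B$. For $l\in I$, let $L_{l,i}$ be a shortest path of $\cL_l$ touching $T_i$; it is disjoint from $T_i$. Remove from $\cL_l$ all the paths touching $T_i$. The new family $\cT$ consists of the members of $\mathcal A$ that touch neither $T_i$ nor any $L_{l,i}$. Such a member $T$ touches a remaining path of $\cL_l$. Otherwise it misses all these paths as well as $L_{l,i}$, and $\phi_l(T)>\phi_l(T_i)$.

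Each step divides $\mu(\cT)$ by at most $2^m$ and then subtracts at most $b+m(r+1)$. So we can perform $h$ steps, after which $|I|\ge\binom h2$. Assign a distinct $l\in I$ to each pair $\{i,j\}$. The connected set $L_{l,i}\cup L_{l,j}$ is disjoint from $T_1,\dots,T_h$, and among them it touches exactly $T_i$ and $T_j$. We have found the 1-subdivision of $K_h$ as an induced minor, a contradiction.
\end{proof}

If the members of $\cT$ are pairwise anticomplete, or are single vertices, we can take $b=1$ and let $\mu$ be the least size of a dominating set. Theorem~\ref{thm:coarse} then allows columns of arbitrary radius.

\begin{lemma}\label{lem:columns}
There are $m'$ and $g'$ with the following property. Let $\cT$ be a family of pairwise anticomplete connected sets of $G\in\cG$. Suppose that there are $m'$ connected sets, pairwise at distance more than $4\rho+1$, each of which meets every member of $\cT$. Then $\cT$ is dominated by at most $g'$ vertices.
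\end{lemma}

\begin{proof}
Let $m'=m+c_0$ and $g'=c_0^m g(\rho,1)$, and call the $m'$ sets columns. Let $\mu$ be the least size of a dominating set, and suppose that $\mu(\cT)>g'$.

In the subgraph induced by the members of $\cT$ and the columns, the unions of one member and one column form a bramble. Take $c_0$ balls of radius $\rho$ of this subgraph that hit it. Each ball meets at most one column, so some column is missed, and the balls hit $\cT$. One ball therefore meets a subfamily with $\mu\ge\mu(\cT)/c_0>1$. This ball meets a column, since otherwise it lies in a single member.

Restrict $\cT$ to this subfamily, discard this column, and repeat until $m$ balls have been found. They meet distinct columns, so they are pairwise anticomplete. The final family has $\mu>g(\rho,1)$, contrary to Lemma~\ref{lem:star}.
\end{proof}

\section{Thinning along a chain}\label{sec:thin}

Let $K$ be a graph and $\Lambda\subseteq V(K)$. Let $t$ assign a real \emph{time} to each vertex outside $\Lambda$, and write $V_I=t^{-1}(I)$ for an interval $I$. We call $(\Lambda,t)$ a \emph{chain of complexity $\omega$} if:
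\begin{enumerate}[label=(C\arabic*),nosep]
\item $|t(u)-t(v)|\le1$ for every edge $uv$ of $K-\Lambda$;
\item for every unit interval $I$, at most $\omega$ vertices of $\Lambda$ have a neighbor in $V_I$;
\item for every interval $I=[a,a+\omega]$, there are at most $\omega$ connected subsets of $V_I$ whose union meets every path of $K-\Lambda$ from time at most $a$ to time at least $a+\omega$.
\end{enumerate}
A set is \emph{$\omega$-sparse} if it avoids $\Lambda$ and has at most $\omega$ vertices in $V_I$ for every unit interval $I$. A set $X$ is \emph{$x$-local} if $t(X\setminus\Lambda)$ is covered by $x$ unit intervals.

The following lemma is our main tool. The size of $\Gamma$ does not appear in its bounds.

\begin{lemma}[Thinning]\label{lem:thin}
For every $\omega$ there is an $\omega'$ with the following property. Let $K\in\cG$ have a chain $(\Lambda,t)$ of complexity $\omega$, and let $\Gamma$ be $\omega$-sparse. Let $Y\subseteq V(K)$ contain at most $\omega$ neighbors of each vertex of $\Gamma$, and fix at most $\omega$ pairs of vertex sets. Then $K$ has an induced subgraph $K'$ containing $\Gamma\cup\Lambda\cup Y$ such that:
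\begin{enumerate}[label=(\roman*),nosep]
\item every vertex of $\Gamma$ has degree at most $\omega'$ in $K'$;
\item $(\Lambda,t)$ restricts to a chain of complexity $\omega'$ in $K'$;
\item if an $x$-local set $X\subseteq V(K)$ separates one of the pairs in $K'$, then $X\cup N_K[\Gamma']$ separates it in $K$, for some $\Gamma'\subseteq\Gamma$ with $|\Gamma'|\le\omega'x$.
\end{enumerate}
\end{lemma}

\begin{proof}
Here ``bounded'' means bounded in terms of $\omega$. Let $\ell=m'(\omega+4\rho+2)+2$ and $I_j=[j\ell,(j+1)\ell]$ for $j\in\mathbb Z$. A path \emph{crosses} $I_j$ if it lies in $V_{I_j}$ and goes from time at most $j\ell+1$ to time at least $(j+1)\ell-1$.

\smallskip\noindent\emph{Shields.}
Let $\cT_j$ be the family of components of $K[V_{I_j}\setminus N[\Gamma]]$ that contain a path crossing $I_j$. Choose $m'$ intervals of length $\omega$ in $[j\ell+1,(j+1)\ell-1]$, with gaps of at least $4\rho+2$. For each of these intervals, every member of $\cT_j$ meets one of the sets given by (C3). This divides $\cT_j$ into at most $\omega^{m'}$ subfamilies, and by (C1), Lemma~\ref{lem:columns} applies to each of them in $K-\Lambda$. So a bounded set of vertices of $K-\Lambda$ dominates $\cT_j$, and we may assume that their times are within $1$ of $I_j$. Let $U_j$ consist of these vertices and of the vertices of $\Gamma$ whose times are within $1$ of $I_j$.

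For each $u\in U_j$, form a \emph{shield} consisting of $N[u]\setminus\Lambda$ and of the members of $\cT_j$ touched by $u$. The times of this shield are within $2$ of $I_j$. A path crossing $I_j$ either meets $N[\Gamma]$ or lies in a member of $\cT_j$, so it meets one of these shields. In particular, the times along a path that avoids $\Lambda$ and all shields differ by less than $2\ell$.

\smallskip\noindent\emph{Links.}
Let $J_j=[j\ell,(j+4)\ell]$. The \emph{ports} of $J_j$ are the sets in the given pairs, the shields meeting $V_{J_j}$, and the single vertices of $\Lambda$ with a neighbor in $V_{J_j}$. Their number is bounded. For any two ports, choose a path $P$ between them that lies in $V_{J_j}$, if there is one. We allow an end of $P$ to lie outside $V_{J_j}$ when its port is a vertex of $\Lambda$.

Consider the subgraph induced by $P$ and the vertices of $\Gamma$ whose times are within $1$ of $J_j$. Replace $P$ by a shortest path with the same ends in this subgraph, and call the result a \emph{link} of $J_j$. A vertex of $\Gamma$ whose time is within $1$ of $J_j$ has at most three neighbors on the link. For any other vertex of $\Gamma$, all its neighbors on the link are in $\Gamma\cup\Lambda$.

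Obtain $K'$ by deleting every neighbor of $\Gamma$ that is not in $\Gamma\cup\Lambda\cup Y$, in some $U_j$, or on a link. Then (i) holds. No vertex of any $U_j$ or of a member of any $\cT_j$ is deleted, so what remains of each shield is connected. This gives (ii).

\smallskip\noindent\emph{Rerouting.}
For (iii), let $\Gamma'$ consist of the vertices of $\Gamma$ whose times are within $7\ell$ of $t(X\setminus\Lambda)$. Its size is at most a bounded multiple of $x$. Suppose that $K$ has a path $Q$ that joins one of the pairs $(A,B)$ and avoids $X\cup N[\Gamma']$. We find an $A$--$B$ path in $K'-X$.

Cut $Q$ into segments at each vertex that lies in $\Lambda$ or in a shield. Give each cutting vertex a port: the vertex itself, or a shield containing it. The first segment starts at the port $A$ and the last one ends at the port $B$; these two segments may be trivial. Keep all the segments that lie in $K'$.

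Any other segment contains a deleted vertex. This vertex has a neighbor in $\Gamma\setminus\Gamma'$, so its time is more than $7\ell-1$ away from $t(X\setminus\Lambda)$. The times of the segment differ by at most $2\ell+2$, so they lie in some $J_j$. Replace the segment by the link of $J_j$ between the same ports. This link and all the shields that are ports of $J_j$ have their times within $6\ell$ of the time of the deleted vertex. Also, any vertex of $\Lambda$ on the link lies on $Q$. So the link and these shields avoid $X$.

Two consecutive pieces now either share an end, or end in a common shield that avoids $X$ and is connected in $K'$. Hence $K'-X$ contains an $A$--$B$ path.
\end{proof}

\section{The linkage theorem}\label{sec:link}

\begin{theorem}\label{thm:link}
For every $p$ there is a $D$ such that, if $(A_1,B_1),\dots,(A_p,B_p)$ are $D$-robust pairs in $G\in\cG$, then there are pairwise anticomplete paths $P_1,\dots,P_p$, where $P_j$ joins $A_j$ to $B_j$.
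\end{theorem}

\begin{proof}
Let $x=f(c_0,p)$. By Lemma~\ref{lem:pack} and Theorem~\ref{thm:coarse}, it suffices to find an induced subgraph in which no pair is separated by $x$ balls of radius $\rho$ of that subgraph. In this proof, ``bounded'' means bounded in terms of $H$ and $p$, independently of $D$. We choose $D$ last.

We perform $\nu=p(x+1)$ rounds, and devote $x+1$ of them to each pair. Let $s=x(d+1)+1$ and $\delta_{\nu+1}=0$, and for $i=\nu,\dots,1$ let
\[
r_i=4\rho+2\delta_{i+1},\qquad \delta_i=\delta_{i+1}+s(r_i+1).
\]
Round $i$ applies Lemma~\ref{lem:thin} exactly $s(r_i+1)$ times, so there are $\delta_i$ applications from round $i$ onward. Starting from $G_0=G$, round $i$ produces an induced subgraph $G_i$ of $G_{i-1}$ and a set $S_i\subseteq V(G_{i-1})$ such that:
\begin{enumerate}[label=(\alph*),nosep]
\item in $G_{i-1}$, the set $S_i$ is at distance more than $2\rho$ from $F_i=(S_1\cup\dots\cup S_{i-1})\cap V(G_{i-1})$;
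\item every vertex of $G_{i-1}$ has a bounded number of neighbors in $S_i$;
\item in $G_i$, the vertices within distance $r_i$ of $S_i\cap V(G_i)$ have bounded degree;
\item all pairs are $(D/\gamma_i)$-robust in $G_i$, for some bounded $\gamma_i$.
\end{enumerate}

\smallskip\noindent\emph{Setting up round $i$.}
Let $(A,B)$ be the pair of the round. Let $V_0$ be the set of vertices within distance $2\rho$ of $F_i$ in $G_{i-1}$. By (c) for the earlier rounds, there is a bounded $M$ such that the vertices of $G_{i-1}$ within distance $4\rho+2\delta_i$ of $F_i$ have degree at most $M$. Hence a ball of radius $\rho+\delta_i$ of $G_{i-1}$ that meets $V_0$ has at most $b=(M+1)^{\rho+\delta_i}$ vertices. Let $n=xb+1$.

Apply Lemma~\ref{lem:shift} to $G_{i-1}-V_0$, with $s$ partitions and the diameter $2(\rho+\delta_i)$. Let $R$ be the resulting bound on the diameter of the classes. The round has one step for each partition $\sigma=1,\dots,s$. Step $\sigma$ turns $K_{\sigma-1}$ into $K_\sigma$, where $K_0=G_{i-1}$ and $K_s=G_i$. It may restore deleted vertices of $G_{i-1}$, but only ones that it puts in $S_i$.

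During the round, we maintain that no pair is separated in the current graph by $N_{G_{i-1}}[Z]$ for any $Z\subseteq V(G_{i-1})$ with $|Z|\le D/\gamma$. Here $\gamma$ increases but stays bounded. This will give (d).

\smallskip\noindent\emph{The flow of step $\sigma$.}
A \emph{cell} is either a single vertex of $V_0\cap V(K_{\sigma-1})$, or a component of the subgraph of $K_{\sigma-1}$ induced by a class of partition $\sigma$. Form a network with two kinds of nodes:
\begin{itemize}[nosep]
\item each cell, with cost $0$ and capacity $1$;
\item a \emph{paid node} $\{v\}$ for each $v\in V(G_{i-1})\setminus V_0$, with cost $1$ and infinite capacity.
\end{itemize}
Two nodes are adjacent if their sets touch. The sources are the nodes meeting $A$, and the sinks are the nodes meeting $B$. For large $D$, no $n$ vertices of $V_0$ separate $(A,B)$ in $K_{\sigma-1}$, so the network has a flow of value $n$. Take an integral one of minimum cost, consisting of $n$ paths. Let $S$ be the set of vertices whose paid nodes it uses. Add $S$ to $S_i$, and let $K=G[V(K_{\sigma-1})\cup S]$. Property (a) is clear.

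By linear programming duality, we can give nonnegative lengths to the nodes so that paid nodes have length $1$, unused cells have length $0$, and each flow path is a shortest source--sink path. A cell outside $V_0$ has length at most $R+1$, since a path could use at most $R+1$ paid nodes instead.

For a node $\alpha$, let $e(\alpha)$ be the least length of a path from a source to $\alpha$, counting $\alpha$ itself. Let $J(\alpha)$ be the closed interval that ends at $e(\alpha)$ and has the same length as $\alpha$. For unreachable nodes, set $e(\alpha)=0$ and $J(\alpha)=\{0\}$. Adjacent nodes have intersecting intervals, and the intervals along a flow path follow one another end to end.

\smallskip\noindent\emph{The chain.}
Let $\Lambda$ consist of the vertices of $V_0$ whose cells have length more than $1$. For the other vertices of $V_0\cap V(K)$, let $t(v)$ be the value of $e$ at the cell of $v$. For $v\in V(G_{i-1})\setminus V_0$, let $t(v)$ be the value of $e$ at the paid node of $v$.

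We check that $(\Lambda,t)$ is a chain of bounded complexity in $K$. Condition (C1) is immediate. If a vertex of $\Lambda$ has a neighbor with time in $[a,a+1]$, then its interval meets $[a-1,a+1]$. Each flow path contains at most four such vertices, which gives (C2).

For (C3), fix $\theta$ and consider a path of $K-\Lambda$ from time at most $\theta-2$ to time at least $\theta+2$. Replace each of its vertices by its cell, or by its paid node if it is not in $K_{\sigma-1}$. The intervals of these nodes have a connected union, with points on both sides of $\theta$. So one of them has positive length and contains $\theta$. The corresponding node is used by the flow, and the flow uses at most $2n$ nodes of positive length whose intervals contain $\theta$. Apart from vertices of $\Lambda$, these nodes are connected sets of $K$ with times within $R+2$ of $\theta$. This proves (C3).

The set $S$ is $2n$-sparse. A vertex of $G_{i-1}-V_0$ thus has at most $4n$ neighbors in $S$, and a vertex of $V_0$ has at most $M$. This gives (b). Similarly, $N_{G_{i-1}}[Z]\cap V(K)$ is $(M+2)|Z|$-local for every $Z\subseteq V(G_{i-1})$.

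\smallskip\noindent\emph{Routes.}
Each of the $n$ flow paths defines a \emph{route} $W$, initially the union of its cells. For the rest of the proof, we keep an $A$--$B$ path of the current graph inside $S_i\cup W$. To do so, we allow $W$ to grow.

Whenever we are about to apply Lemma~\ref{lem:thin} with a set $\Gamma$, in this round or a later one, we add to $W$ the vertices of $\Gamma\setminus S_i$ that have a neighbor in $W$. We then take a shortest $A$--$B$ path of the current graph inside $S_i\cup W$. The set $Y$ in the lemma is the union of these paths over all the routes created so far, whose number is bounded.

A vertex of $\Gamma$ in $S_i\cup W$ has at most three neighbors on the path of $W$. For any other vertex of $\Gamma$, all its neighbors on this path lie in $S_i\cup\Gamma$, and their number is bounded by (b) and the sparsity of $\Gamma$. So $Y$ satisfies the hypothesis of the lemma. Every vertex added to $W$ belongs to $K_{\sigma-1}$. Therefore
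\begin{equation}\label{eq:drift}
W\text{ stays within distance }\delta_i\text{ of its initial value in }K_{\sigma-1}.
\end{equation}

\smallskip\noindent\emph{Thinning.}
For $k=0,\dots,r_i$, apply Lemma~\ref{lem:thin} to the current graph and the $p$ pairs, where $\Gamma$ is the set of vertices outside $\Lambda$ within distance $k$ of $S$. By (ii), the chain keeps bounded complexity. After the first application, each set $\Gamma$ lies in the closed neighborhood of the previous one together with $N(\Lambda)$. So it is boundedly sparse, by (i), (C1), (C2) and the fact that vertices of $\Lambda$ have degree at most $M$. By (iii) and the locality of neighborhoods, each application multiplies $\gamma$ by a bounded factor. Let $K_\sigma$ be the resulting graph. In it, all vertices within distance $r_i$ of $S$ have bounded degree.

After the last step, let $v$ be within distance $r_i$ of $S_i$ in $G_i$, and take a shortest path from $v$ to $S_i$. Suppose that its end was put in $S_i$ at step $\sigma$. Its other vertices are outside $S_i$, so the whole path lies in $K_\sigma$. Hence $v$ has bounded degree in $K_\sigma$. Since then it has only gained neighbors in $S_i$, so (b) gives (c). This completes round $i$.

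\smallskip\noindent\emph{Conclusion.}
Consider $x$ balls of radius $\rho$ in $G_\nu$, and one of the pairs $(A,B)$. By (a), each ball meets at most one of the sets $S_i$. So there is a round $i$ devoted to $(A,B)$ such that all the balls avoid $S_i$.

Consider the concentric balls of radius $\rho+\delta_i$ in $G_{i-1}$. Those meeting $V_0$ have at most $b$ vertices. Choose $\sigma$ so that each of the others lies in a single class of partition $\sigma$ of round $i$.

Each original ball avoids $S_i$, and hence lies in $K_{\sigma-1}$. The vertices within distance $\delta_i$ of it in $K_{\sigma-1}$ form a connected subset of the concentric ball. This subset either has at most $b$ vertices or lies in a single cell. So these $x$ subsets meet at most $xb<n$ cells of step $\sigma$, and one flow path uses none of these cells. By~\eqref{eq:drift}, its route avoids the original balls, and so does the $A$--$B$ path of $G_\nu$ kept for this route. Thus the balls do not separate $(A,B)$.
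\end{proof}

\section{Spiders and brambles}\label{sec:spider}

Fix a bramble of a graph $G$. The \emph{rank} $\rk(X)$ of a vertex set $X$ is the least size of a set $Z$ such that $\beta(N[Z])\cap X=\emptyset$. Rank is monotone and subadditive, and $\rk(N[Z])\le|Z|$. The \emph{order} of the bramble is $\rk(V(G))$, which is the least number of vertices dominating it.

If $Z_U$ witnesses the rank of $U$, then $\beta(N[Z_U\cup Z])\subseteq\beta(U\cup N[Z])$ for every $Z$. The members avoiding $U$ form a bramble of $G-U$, and it follows that
\begin{equation}\label{eq:rank}
\rk_{G-U}(X\setminus U)\ge\rk(X)-\rk(U).
\end{equation}

A \emph{spider} is a pair $(U,A)$ of disjoint vertex sets for which there are connected sets $L_a\subseteq U$, $a\in A$, that have a common vertex and satisfy $N(L_a)\setminus U=\{a\}$. We call the sets $L_a$ its \emph{legs}.

\begin{lemma}\label{lem:spider}
For every $x$ there is $u(x)$ with the following property. If a bramble of $G\in\cG$ has order more than $u(x)$, then there is a spider $(U,A)$ with $\rk(U)\le u(x)$ and $\rk_{G-U}(A)>x$.
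\end{lemma}

\begin{proof}
Let $r=\rho+1$ and $n=mx+1$, and let
\begin{gather*}
k_1=n(r+1)+2^ng(8r+2,1),\qquad k_2=k_1+x+1,\qquad k_3=1+n(r+1+k_2),\\
k_4=2m(k_3+r+1),\qquad k_5=k_4+n+x+1.
\end{gather*}
Let $q$ be large in terms of these numbers, and let $u(x)=2q+k_1+k_5$.

A \emph{frame} consists of connected sets $L_1,\dots,L_n$ with a common vertex, pairwise anticomplete connected sets $T_1,\dots,T_n$, and a set $U_0\supseteq\bigcup_jN[L_j]$ of rank at most $u(x)$, such that:
\begin{enumerate}[label=(F\arabic*),nosep]
\item $T_j$ is anticomplete to $L_i$ for $i\ne j$, is disjoint from $L_j$, and has exactly one vertex $a_j$ in $N(L_j)$;
\item every vertex outside $U_0$ touches at most $m$ of the sets $T_j$;
\item $N[T_j]$ meets $\beta(U_0\cup N[X])$ for every $j$ and every set $X$ of at most $x$ vertices.
\end{enumerate}
A frame yields the required spider, with $U=U_0\setminus\bigcup_jT_j$ and $A=\{a_1,\dots,a_n\}$. Indeed, let $X$ consist of at most $x$ vertices of $G-U$. By (F2), some $T_j$ avoids $N[X]$, and by (F3) it is then contained in $\beta(U\cup N[X])$. So suppose that there is no frame.

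Call a connected set $C$ \emph{big} if it has radius at most $r$ and $\rk(N[C])>k_3$. Call a connected set $\Omega$ \emph{deep} if it has radius at most $3r+1$, and $\Omega\setminus N[L]$ contains a big set for every set $L$ of at most $r+1$ vertices of $G$.

\begin{claim}\label{cl:deep}
For every connected set $C$ of radius at most $r$, there is a set $Z_C$ of at most $k_3$ vertices such that no deep set avoiding $N[Z_C]$ touches $C$.
\end{claim}

Suppose not. Let $o$ be a center of $C$, and let $\cL_0$ be the set of paths of $C$ that start at $o$ and have length at most $r$. An \emph{anchor} for $L\in\cL_0$ is a connected set $T$ of radius at most $8r+2$ with $\rk(N[T])=k_2$, which is disjoint from $L$ and has exactly one vertex in $N(L)$.

If a deep set $\Omega$ avoids $o$ and touches a path of $\cL_0$, then it contains an anchor for a prefix of that path. To see this, take the shortest prefix $L$ touching $\Omega$; it is disjoint from $\Omega$. Take a big set in $\Omega\setminus N[L]$ and a shortest path in $\Omega$ from $N(L)$ to this big set. Their union has exactly one vertex $a$ in $N(L)$. Order the union by distance from $a$ within it. Each vertex increases the rank of the closed neighborhood by at most one, so some initial segment is an anchor.

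Let $Z_0=\{o\}$. We construct increasing sets $Z_j$ and decreasing prefix-closed families $\cL_j$ with the following property, which holds for $j=0$:
\begin{quote}
for every $Z\supseteq Z_j$ with $|Z|\le k_3$, some deep set avoiding $N[Z]$ touches a path of $\cL_j$.
\end{quote}
Such a deep set lies in $\beta(N[Z])$, because it is connected and contains a big set.

Consider the anchors for paths of $\cL_j$ that lie in $\beta(N[Z_j])$; there is at least one. Choose among them an anchor $T_{j+1}$ touching as few paths of $\cL_j$ as possible, say an anchor for $L_{j+1}$. Let $\cL_{j+1}$ consist of the paths of $\cL_j$ that it does not touch. Obtain $Z_{j+1}$ from $Z_j$ by adding $L_{j+1}$ and $k_2$ vertices witnessing the rank of $N[T_{j+1}]$.

To check the property, let $Z\supseteq Z_{j+1}$ with $|Z|\le k_3$. Take a deep set that avoids $N[Z]$ and touches a path of $\cL_j$. It contains an anchor $T$ that was a candidate for $T_{j+1}$. Since $T$ does not touch $L_{j+1}$, the choice of $T_{j+1}$ implies that $T$ touches a path of $\cL_{j+1}$, as required.

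After $n$ steps, the sets $T_j$ are pairwise anticomplete and (F1) holds. By Lemma~\ref{lem:star}, the vertices touching any $m$ given sets $T_j$ are dominated by $g(8r+2,1)$ vertices. So there is a set $Z^*$ of at most $k_1$ vertices that contains every $L_j$ and such that $U_0=N[Z^*]$ satisfies (F2). Finally, (F3) holds because $k_2>k_1+x$. We have found a frame, which proves Claim~\ref{cl:deep}.

\medskip
Grow a connected set inside $\beta(\emptyset)$, one vertex at a time, until we obtain $Q$ with $\rk(N[Q])=q$. Write $\beta_Q(Z)=\beta(N[Q\cup Z])$. Let $\rk_Q(X)$ be the least size of a set $Z$ with $\beta_Q(Z)\cap X=\emptyset$. A \emph{branch} is a pair $(v,T)$ where $v\in N(Q)$, the set $T\subseteq\beta_Q(\emptyset)$ is connected, $v$ has exactly one neighbor in $T$, and $\rk_Q(N[T])=k_5$. The branch \emph{survives} $Z$ if $v\notin N[Z]$ and $T\subseteq\beta_Q(Z)$.

Some branch survives any given set $Z$ with $|Z|<q$. This takes two steps of Gy\'arf\'as' path argument~\cite{Gyarfas}. The set $\beta(N[Z])$ meets $N[Q]$ and contains the nonempty set $\beta_Q(Z)$. So some $v\in N(Q)\setminus N[Z]$ has a neighbor in $\beta_Q(Z)$. In the same way, some $a\in N(v)\cap\beta_Q(Z)$ has a neighbor in $\beta_Q(Z\cup\{v\})$. The last set has $\rk_Q$ at least $k_5$, since the order exceeds $2q+k_5$. Grow $T$ from $a$ into this set until $\rk_Q(N[T])=k_5$.

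\begin{claim}\label{cl:cut}
If $|Z|\le k_4$, then there are $f(c_0,n)$ balls of radius $r$ in $G-N[Z]$ such that, for every branch $(v,T)$ surviving $Z$, one of them touches $T$.
\end{claim}

In $G-N[Z]$, consider the closed neighborhoods of the sets $\{v\}\cup T$, over all branches surviving $Z$. If $f(c_0,n)$ balls of radius $\rho$ hit them, we increase the radius by one and are done. Otherwise Lemma~\ref{lem:pack} and Theorem~\ref{thm:coarse} give $n$ such branches $(v_j,T_j)$ whose neighborhoods are disjoint. Let $L_j=Q\cup\{v_j\}$ and $U_0=N[Q\cup Z\cup\{v_1,\dots,v_n\}]$. Then $\rk(U_0)\le u(x)$, conditions (F1) and (F2) are clear, and (F3) holds because $k_5>k_4+n+x$. We have again found a frame, which proves Claim~\ref{cl:cut}.

\medskip
For a family of branches, let $\mu$ be the least size of a set that none of them survives. View a branch $(v,T)$ as a copy of the set $T$. Then $\mu$ is monotone and subadditive, and it satisfies the first two conditions of Lemma~\ref{lem:star} with $b=k_5$. The family $\cT_0$ of all branches has $\mu(\cT_0)\ge q$.

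Let $X_0=\emptyset$, and proceed as follows for $i=1,\dots,2m$. Claim~\ref{cl:cut} gives a ball $C_i$ of radius $r$ in $G-N[X_{i-1}]$ such that the family $\cT_i$ of members of $\cT_{i-1}$ touching it satisfies
\[
\mu(\cT_i)\ge\frac{\mu(\cT_{i-1})-k_4}{f(c_0,n)}.
\]
For large $q$, all these values exceed both $k_3$ and $g(r,k_5)$. In particular, $C_i$ is big.

Suppose that $C_i$ touches an earlier ball $C_j$. Let $\Omega_i$ be the ball of radius $3r+1$ in $G-N[X_{i-1}]$ with the same center as $C_i$. We will have $Z_{C_j}\subseteq X_{i-1}$, so $\Omega_i$ is not deep by Claim~\ref{cl:deep}. Choose a set $E_i$ of at most $r+1$ vertices such that $\Omega_i\setminus N[E_i]$ contains no big set. If $C_i$ touches no earlier ball, let $E_i=\emptyset$. In both cases, let $X_i=X_{i-1}\cup Z_{C_i}\cup E_i$. This set has size at most $k_4$.

A ball $C_i$ that touches an earlier ball touches no later one, since the later ball would be a big set in $\Omega_i\setminus N[E_i]$. So the balls touching an earlier ball are pairwise anticomplete, and so are the others. One of these two groups has at least $m$ balls, and they touch every member of $\cT_{2m}$. This contradicts Lemma~\ref{lem:star}.
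\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:bramble}]
Let $D$ be given by Theorem~\ref{thm:link} for $p=\binom h2$. For $i=h,\dots,1$, let $x_i=D+\sum_{j>i}u(x_j)$, and let $c=\sum_iu(x_i)$. Suppose that $G_0\in\cG$ has a bramble of order more than $c$.

By~\eqref{eq:rank}, we can apply Lemma~\ref{lem:spider} with $x_1,\dots,x_h$ in turn. We obtain a spider $(U_i,A_i)$ of $G_{i-1}$, and set $G_i=G_{i-1}-U_i$. By~\eqref{eq:rank} again, each $A_i\cap V(G_h)$ has rank more than $D$ in $G_h$. So in $G_h$, the connected set $\beta(N[Z])$ meets every $A_i$ whenever $|Z|\le D$, and all the pairs $(A_i,A_j)$ are $D$-robust. Theorem~\ref{thm:link} gives pairwise anticomplete paths $P_{ij}$ in $G_h$, where $P_{ij}$ joins $A_i$ to $A_j$.

For each $i$, take the end in $A_i$ of each path $P_{ij}$, and let $Q_i\subseteq U_i$ be the union of the legs of these ends. The set $Q_i$ is connected, and its neighbors in $G_i$ are exactly these ends. Hence $Q_i$ is anticomplete to $Q_j$ for $j>i$, and the only paths it touches are the paths $P_{ij}$. So the 1-subdivision of $K_h$ is an induced minor of $G_0$, a contradiction.
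\end{proof}

\section{Separators, decompositions and packings}\label{sec:cons}

\begin{proof}[Proof of Theorem~\ref{thm:sep}]
The connected sets with more than half of the total weight form a bramble. Apply Theorem~\ref{thm:bramble}.
\end{proof}

Whether such separators yield tree-decompositions is a question raised in~\cite{ACKPPR}; see also~\cite{CCK}. We adapt the classical construction, using that Theorem~\ref{thm:sep} applies to every induced subgraph.

\begin{proof}[Proof of Theorem~\ref{thm:grid}]
Let $D$ be the constant of Theorem~\ref{thm:sep} and let $b=5(D+2)^3$. Say that $X$ \emph{guards} a connected set $C$ if $C\cap N[X]=\emptyset$, $N(C)\subseteq N[X]$, $|X|\le b$, and every subgraph of $G[X]$ has a vertex of degree at most $2D+1$. We show by induction on $|C|$ that $G[N[C]]$ then has a tree-decomposition with $N(C)$ inside a bag, in which every bag is covered by $b+D+1$ closed neighborhoods of $G$. The theorem follows, since the empty set guards each component of $G$.

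Call a vertex of $N[C]$ \emph{light} if it has at most $D+1$ neighbors in $X$. All vertices of $C$ are light. Take an independent set $X'\subseteq X$ with $|X'|\ge|X|/(2D+2)$, and let $G'$ be induced by $X'$ and the light vertices. Apply Theorem~\ref{thm:sep} to $G'$, with unit weights on $X'$ and zero weights elsewhere. Add a vertex of $C$ to the resulting set, and call it $Z$. The root bag is $N(C)\cup(C\cap N[Z])$, which is contained in $N[X\cup Z]$.

It remains to guard each component $C'$ of $G[C\setminus N[Z]]$. The vertices of $Z\setminus X$ are light, so $X\cup Z$ satisfies all the conditions except possibly the size bound. If it is too large, then $|X'|\ge2(D+1)(D+2)$. At most $(D+1)^2$ vertices of $X'$ are in $N[Z]$, and at most half of $X'$ lies in the component $C''$ of $G'-N[Z]$ containing $C'$. So there is a set $X''$ of $D+1$ vertices of $X'$ outside $N[Z]\cup C''$.

The set $(X\cup Z)\setminus X''$ guards $C'$. Indeed, a vertex $v\in N(C')\setminus N[Z]$ lies in $N(C)$, so it has a neighbor in $X$. If $v$ is light, then it lies in $C''$ and has no neighbor in $X''$. Otherwise it has more than $|X''|$ neighbors in $X$. In both cases it has a neighbor in $X\setminus X''$.
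\end{proof}

Closed neighborhoods are balls of radius one. So Theorem~\ref{thm:bramble} and Lemma~\ref{lem:pack} give the following.

\begin{theorem}\label{thm:families}
For every planar graph $H$ and every $k$, there is a $c$ with the following property. Let $\cF_1,\dots,\cF_k$ be families of connected sets in a graph with no $H$ induced minor. Then either there are pairwise anticomplete sets $F_1\in\cF_1,\dots,F_k\in\cF_k$, or some $\cF_i$ is dominated by at most $c$ vertices.
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{thm:EP}]
Suppose that $G$ does not have $k$ pairwise anticomplete induced minor models of $H$. Then $G$ excludes as an induced minor the disjoint union of $k$ copies of $H$, which is planar. For each component $H_i$ of $H$, take $k$ copies of the family of vertex sets of induced minor models of $H_i$, and apply Theorem~\ref{thm:families} to all these families. The first outcome would give $k$ anticomplete models of $H$. So for some $i$ there is a set $Z$, of size bounded in terms of $H$ and $k$, such that $G-N[Z]$ has no $H_i$ induced minor. It then has no $H$ induced minor either.
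\end{proof}

The same argument, applied to the families of minor models, gives Theorem~1 of~\cite{CRT}.

\end{document}
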